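# Dynamical moduli spaces with large level structure are irreducible and of general type

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the conjecture of Doyle and Silverman that the moduli space of degree $d$ endomorphisms of $\mathbb P^N$ with a sufficiently large preperiodic portrait is, when nonempty, an irreducible variety of general type. This holds for all $N\ge1$ and $d\ge2$.

## 1. Introduction

We work over $\mathbb C$. Fix $N\ge1$ and $d\ge2$. Let $\mathrm{End}$ be the space of degree $d$ endomorphisms of $\mathbb P^N$, and let $M=\mathrm{End}/\mathrm{PGL}_{N+1}$. Put $k=\dim M$ and $D=d^N$.

A *portrait* is a finite set $\mathcal P$ with a self-map (an unweighted preperiodic portrait in the language of [DS]). Let $\mathrm{End}[\mathcal P]$ be the space of maps $f$ together with an equivariant injection $\mathcal P\to\mathbb P^N$, and let $M[\mathcal P]$ be its quotient by conjugation. A point has *type* $(a,b)$ if it has exact preperiod $a$ and exact eventual period $b$. We write $M(a,b)$ for the moduli space of maps with a marked point of that type. Thus $M(0,n)$ is the dynamical analogue of the modular curve $Y_1(n)$.

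Doyle and Silverman conjectured that $M[\mathcal P]$ is empty, or irreducible and of general type, once $\mathcal P$ is large [DS, Conjecture 10.6]. See also [B+, Conjecture 10.13].

**Previous results.**

- For $(N,d)=(1,2)$, Blanc, Canci and Elkies [BCE] proved that $M(0,n)$ is rational for $n\le5$ and of general type for $n=6$. Diaz [Di] treated the other unions of cycles with at most six points. He obtained general type for portraits containing a 6-cycle, or a 5-cycle and a fixed point. General type of $M(0,n)$ for large $n$ remains a hypothesis in [Di].
- Over one-parameter families, growth of the genus and gonality of dynatomic curves is known for $z^d+c$ (see Doyle–Poonen [DP]). Ji and Xie [JX] proved it for generic sequences in all bifurcating one-parameter families.
- Irreducibility is known for one marked orbit (Fakhruddin [Fa]) and for unions of cycles (Gorbovickis–Taflin [GT]).

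**Theorem 1.** *Let $N\ge1$ and $d\ge2$.*

1. *For every portrait $\mathcal P$, the space $M[\mathcal P]$ is empty or irreducible.*
2. *There is $C(N,d)$ such that every nonempty $M[\mathcal P]$ with $|\mathcal P|\ge C(N,d)$ is of general type.*

Part 2 follows from a quantitative statement.

**Theorem 2.** *Fix a projective compactification $\overline M$ of $M$, an ample class $H$ on it, a number $\eta\in(0,1)$ and an integer $b\ge1$. Let $W$ be a smooth projective model of $M(0,n)$ or of $M(n+1,b)$ on which the forgetful map $q:W\to\overline M$ is a morphism. For all large $n$, the class $K_W-n^{1-\eta}q^*H$ is big.*

We do not compute the thresholds. In particular, we do not decide whether $n\ge6$ suffices for quadratic rational maps.

**The idea.** It comes from Milnor's proof of [Mi, Theorem 4.2]. On the curve of quadratic polynomials with a marked $n$-cycle, each coordinate of the cycle has degree about $2^n/2$. The multiplier has degree $n$ times larger, because the cycle can pass through the critical point at any of its $n$ positions.

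We replace the multiplier by the derivatives of marked points with respect to parameters. Their polar divisors are bounded by the canonical class plus a fixed class from the base. An orbit can make $k$ independent passages near the critical set in about $n^k$ ways. This makes the joint degree of $k$ such derivatives so large that the canonical class must be big.

The inverse branches of §4 follow Briend–Duval [BD]. The parameter selection of §5 is in the spirit of Benedicks–Carleson and Rees. The use of unicritical products in §2 follows [Fa].

We use maximum norms on affine spaces, and $\mathbb D(t,r)$ denotes a polydisc. In estimates, $C$ and $c$ are positive constants independent of $n$ and of the objects being counted.

## 2. Irreducibility

Fix $\beta\ge1$ and let $S_a(f)=\{z:f^{a+\beta}(z)=f^a(z)\}$. Call a point of $S_a(f)$ *unramified* if its orbit avoids the critical set and $1$ is not an eigenvalue of $Df^\beta$ on its cycle. Such points move holomorphically with $f$. For general $f$ all points of $S_a(f)$ are unramified [Fa, proof of Proposition 3.3, and Corollary 3.5]. Then $S_a(f)$ consists of cycles with complete preimage trees attached.

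**Proposition 2.1.** *The monodromy group of $S_a$ over $\mathrm{End}$ consists of all permutations commuting with $f$.*

*Proof.* Let $a=0$. For $N\ge2$ this is the theorem of [GT] that the space of endomorphisms with any number of marked periodic points, of prescribed periods and in distinct cycles, is irreducible. For $N=1$, the family $x^d+c$ realizes all such permutations fixing $\infty$, by the theorem of Bousch, Lau–Schleicher and Morton [Fa, Theorem 3.2]. The fixed points are permuted transitively, since the condition $f(z)=z$ is linear in $f$. This settles $a=0$.

Let $a\ge1$. By induction it suffices to find, for each $b\mid\beta$, one point $z$ of type $(a-1,b)$ with the following property: every transposition of two nonperiodic preimages of $z$, extended by the identity on $S_a$, is a monodromy. There is nothing to prove if $(a,D)=(1,2)$, so exclude this case.

*Local coordinates.* We use a polynomial $p_c=x^d+c$ supplied by [Fa, §4, in particular Lemmas 4.2 and 4.4].

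- If $a\ge2$, then $0$ has type $(a,b)$ and $c$ is a simple root of $p_c^{a+b}(0)-p_c^a(0)$.
- If $a=1$, then $0$ has period $b$ and $c$ is a simple root of $p_c^b(0)$.

Consider maps $f=F/F_0$, with $F_0(0)=1$, near the product $(p_c,\dots,p_c)$ on $\mathbb C^N$. If $a=1$, restrict to those for which $0$ has period $b$. The points of $S_{a-1}$ away from the hyperplane at infinity $H_\infty$ move holomorphically. Let $z=z(f)$ continue $(c,\dots,c)$. Its preimages are the zeros of the polynomial map $\Psi=F-z(f)F_0$.

Since $c$ is a simple root, $(\Psi,F_0)$ are local coordinates. Here $\Psi$ is subject only to $\Psi(0)=0$ when $a=1$. Let $\mathcal N$ be the set of these $\Psi$ whose leading form is in a small ball about $(x_i^d)_i$ and whose lower coefficients are small.

Consider two incidence spaces over $\mathcal N$. In the first we mark two distinct zeros of $\Psi$. In the second, called $I$, we mark a zero and a line in the kernel of $D\Psi$ there. If $a=1$, marked zeros are required to be nonzero.

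Both are connected manifolds. Indeed, the marked data, together with the origin when $a=1$, form a scheme of length at most 3. It imposes independent conditions on the lower coefficients unless $d=2$ and it is collinear of length 3. That case cannot occur, as $\Psi$ has finitely many zeros. So, without the smallness condition on lower coefficients, both spaces are affine bundles over connected manifolds. The scaling $\Psi\mapsto\lambda^d\Psi(x/\lambda)$, with $0<\lambda\le1$, preserves $\mathcal N$ and shrinks any path into it. This proves connectedness.

The first space shows that local monodromy is doubly transitive on the nonperiodic preimages of $z$. It remains to realize one transposition.

*A transposition.* We impose three conditions on a point of $I\times\{F_0\}$. Each fails on an analytic subset, so it suffices to satisfy each separately.

(i) *$\Psi$ has exactly $D-1$ distinct zeros.* This holds for a general singular zero-dimensional complete intersection, since a general tangent hyperplane to a curve is simply tangent at one point. If $a=1$, translate a simple zero to the origin. The global incidence variety is irreducible by the argument above, so (i) holds generically on $I$.

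(ii) *A given $z'\ne z$ in $S_{a-1}$, away from $H_\infty$, is not a critical value.* For $N=1$ this is automatic. Otherwise choose $j$ with $z'_j\ne c$ at the base map. The product map given by $F_0=1$, $\Psi_j=x_j^d$ and $\Psi_i=x_i^d+\epsilon x_i$ for $i\ne j$, with $\epsilon\neq0$ small, satisfies (ii).

(iii) *All points of $S_a$ near $H_\infty$ are unramified.* Choose $\Psi$ whose leading form induces a general endomorphism $g$ of $H_\infty$. Take $F_0=1+\epsilon R$, where $R$ is a form of degree $d-1$ with no zero on $S_a(g)$. Then $H_\infty$ is invariant and carries the map $g$. As $\epsilon\to0$, the points in question tend to $S_a(g)$. The periodic ones are simple and lie on $H_\infty$.

In a coordinate $w$ defining $H_\infty$, the map has the form $w'=w(w^{d-1}+\epsilon R)\cdot(\text{unit})$. Its Jacobian is a unit times
$$dw^{d-1}+\epsilon R+O(|w|^d+|\epsilon w|).$$
So a critical point near $S_a(g)$ has $w^{d-1}\sim-\epsilon R/d$, and its image has $|w'|\asymp|\epsilon|^{d/(d-1)}$. Each of the next $a$ iterates multiplies $|w|$ by a factor comparable to $|\epsilon|$, so none lies on $H_\infty$. Hence the critical point is not in $S_a$. This proves (iii).

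Near a parameter satisfying (i)–(iii), all points of $S_a$ move holomorphically except the two colliding zeros of $\Psi$. These are exchanged by monodromy, because the space of pairs ($\Psi$, zero) is smooth there. ∎

**Proof of Theorem 1(1).** The space $\mathrm{End}[\mathcal P]$ is locally cut out by $N|\mathcal P|$ equations in $\mathrm{End}\times(\mathbb P^N)^{|\mathcal P|}$, and it is quasi-finite over $\mathrm{End}$. So every component dominates $\mathrm{End}$. For general $f$ and suitable $a,\beta$, any two embeddings of $\mathcal P$ lie in $S_a(f)$ and differ by an automorphism of $(S_a(f),f)$. Apply Proposition 2.1. ∎

We will also use the known fact that a general $f$ has no nontrivial automorphism. It follows from the above. Take $a\ge2$ and $\beta$ such that $S_{a-1}$ contains a projective frame. A monodromy fixing $S_{a-1}$ carries an automorphism $\sigma$ to one agreeing with it on the frame, so it commutes with $\sigma$. Hence $\sigma$ commutes with all the transpositions just constructed. It therefore fixes $S_{a-1}$ pointwise, and $\sigma=\mathrm{id}$.

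## 3. A base point with $k$ independent critical relations

Call a critical point $c$ of $f$ *good* if $f$ has the form $(u,s)\mapsto(u^2,s)$ in suitable local coordinates at $c$, and the orbit of $f(c)$ avoids the critical set and lands on a repelling cycle.

Any point $x$ with such an orbit continues holomorphically to nearby maps. Given a tangent vector $\dot f$ to $\mathrm{End}$, the velocity $\alpha(x)$ of the continuation satisfies
$$\alpha(f(x))=Df(x)\alpha(x)+\dot f(x).\tag{1}$$
Let $\theta_c(\dot f)$ be the class of $\alpha(f(c))-\dot f(c)$ in the line $\operatorname{coker}Df(c)$. It vanishes on *trivial* vectors, meaning those tangent to the conjugacy class.

Let $p_L$ be the degree $d$ Lattès map induced by multiplication by $\sqrt{-d}$ on $(\mathbb C/\mathbb Z[\sqrt{-d}])/\pm1$. Its postcritical set is the image of the 2-torsion, and all its critical points are good. The next lemma is infinitesimal Thurston rigidity (compare [BE]).

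**Lemma 3.1.** *Let $p$ be $p_L$, or a polynomial whose finite critical points are good. Let $A$ be a tangent vector at $p$, polynomial of degree at most $d$ in the second case. If all $\theta_c(A)$ vanish, then $A$ is trivial.*

*Proof.* Let $P$ be the postcritical set, so $|P|\ge3$. In the polynomial case put $\alpha(\infty)=0$. Let $Q$ be the space of quadratic differentials with at most simple poles, all in $P$. Put $\langle q,\alpha\rangle=\sum_{x\in P}\operatorname{Res}_x(q\,\alpha(x))$. The residue theorem for $q\,A/p'$, with (1) and $\theta_c(A)=0$, gives $\langle p_*q-q,\alpha\rangle=0$.

The operator $p_*-1$ is invertible on $Q$. For polynomials this is Thurston's contraction $\|p_*q\|<\|q\|$ for $q\ne0$ [DH]. For $p_L$ we have $p_*=-1$. So $\alpha|_P$ annihilates $Q$, and hence extends to a holomorphic vector field on $\mathbb P^1$. Subtracting the corresponding trivial vector, we get $\alpha|_P=0$. Then $A/p'$ is a holomorphic vector field vanishing on $P$, so it is zero. ∎

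**Lemma 3.2.** *There is a monic polynomial $p$ of degree $d$ whose finite critical points are good, whose finite postcritical set $P$ has more than $2d^2$ points, and which has repelling cycles of every period outside $P$.*

*Proof.* The critical points of the Chebyshev polynomial are good and land on fixed points in $\{\pm2\}$. For nearby monic centered $p$, let $v_j(p)$ be the critical values, and let $\hat v_j(p)$ continue the Chebyshev critical values as preperiodic points. By Lemma 3.1 the $v_j-\hat v_j$ are local coordinates.

Choose a periodic point of period greater than $2d^2$, close to the fixed point on which $v_1$ lands. Pull its continuation back many times by the local inverse at that fixed point, and then along the orbit of $\hat v_1$. The resulting function $\tilde v_1$ is arbitrarily close to $\hat v_1$ on a fixed neighborhood. So we can solve $v_1=\tilde v_1$ and $v_j=\hat v_j$ for $j>1$.

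The critical points of this $p$ are good. Hence all its finite cycles are repelling, and each period occurs with the generic number of cycles. The set $P$ contains only one long cycle and fewer than $d$ fixed points. ∎

The map $p_L$ also has repelling cycles of every period outside its postcritical set. That set contains at most two fixed points and, only for odd $d$, one 2-cycle.

For $N=1$ let $f_0=p=p_L$, in a coordinate with $\infty$ postcritical. For $N\ge2$ let $f_0=(p(z_1),\dots,p(z_N))$, with $p$ from Lemma 3.2. In both cases let $P$ be the finite postcritical set of $p$. Let $Y$ be the set of preperiodic points of $p$ whose orbits avoid $P\cup\{\infty\}$. It is infinite, and $p^{-1}(Y)=Y$. Let $\mathcal C$ be the set of points of $\mathbb C^N$ with one coordinate critical for $p$ and all others in $Y$. These are good critical points of $f_0$.

**Lemma 3.3.** *If $\theta_c(\dot f)=0$ for all $c\in\mathcal C$, then $\dot f$ is trivial.*

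*Proof.* For $N=1$ this is Lemma 3.1. Let $N\ge2$. We have $\dot f_i=Q_i-p(z_i)Q_0$, with polynomials $Q_0,\dots,Q_N$ of degree at most $d$.

Fix $i$. Write $x=z_i$, and write $y=(z_l)_{l\ne i}$. For $x\in P$ and $y\in Y^{N-1}$, let $W_x(y)$ be the $i$-th component of $\alpha(x,y)$. For $x$ in $P$ or critical,
$$\dot f_i(x,y)=W_{p(x)}(p(y))-p'(x)W_x(y).\tag{2}$$
Here $p$ acts coordinatewise on $y$, and the last term is omitted when $x$ is critical.

Each $W_x$ is affine. To see this, induct along the critical orbits. By (2), $W_{p(x)}\circ p$ agrees on $Y^{N-1}$ with a polynomial of degree at most $d$. Averaging over the fibers of $p$ shows that $W_{p(x)}$ is a polynomial. Its degree is then at most 1.

Since $\deg_x\dot f_i\le2d<|P|$, equation (2) now gives
$$\dot f_i=A_i(x)+\sum_{l\ne i}\big(B_{il}(x)z_l+C_{il}(x)p(z_l)\big).$$
It also shows that $B_{il}$ vanishes at the critical points, so $B_{il}=-p'b_{il}$ with $\deg b_{il}\le d+1$. Moreover $C_{il}=b_{il}\circ p$ on $P$, hence identically, as $|P|>2d^2$. The coefficient of $z_l^d$ in $Q_i-p(x)Q_0$ is $C_{il}$, so $C_{il}$ is a combination of $1$ and $p$. Thus $b_{il}(x)=b^0_{il}+b^1_{il}x$.

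Now compare terms of degree greater than $d$, using $\deg(xp'-dp)<d$. With $a_i$ the quotient of $A_i$ by $p$, we obtain
$$-Q_0=\text{const}+a_i(z_i)+\sum_{l\ne i}b^1_{il}\,(p(z_l)-dz_l).$$
This holds for every $i$, and $N\ge2$. Hence $-Q_0=\text{const}+\sum_l b_l(p(z_l)-dz_l)$ for some constants $b_l$.

The trivial vector attached to the projective vector field $(\sum b_lz_l)z$ has the same $Q_0$ up to a constant. Subtract it. Then $Q_0$ is constant, all $b^1_{il}$ vanish, and $\deg A_i\le d$. Next subtract the trivial vector attached to the linear field $(b^0_{il})$. This leaves $\dot f_i=A_i(z_i)$, and Lemma 3.1 finishes the proof. ∎

**The slice.** Stabilizers in $\mathrm{PGL}_{N+1}$ are finite, so Lemma 3.3 gives $c_1,\dots,c_k\in\mathcal C$ with independent $\theta_{c_j}$. In the projective space of coefficients, choose a linear $\mathbb P^k$ through $f_0$ transverse to its conjugacy class. Let $B=\mathbb P^k\cap\mathrm{End}$. Then $B\to M$ is dominant and generically finite. Write its maps as $f_t$, with affine coordinates $t$ centered at $f_0$.

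Let $\hat v_j(t)$ continue the preperiodic point $f_0(c_j)$. The Morse lemma with parameters gives parametrizations $Y_j(t,u,s)$ near $c_j$, with $(u,s)\in\mathbb C\times\mathbb C^{N-1}$, and charts $\kappa_j(t,\cdot)$ near $f_0(c_j)$, such that
$$\kappa_j\big(t,f_t(Y_j(t,u,s))\big)=(u^2,s).$$
After translating $s$, we have $\kappa_j(t,\hat v_j(t))=(\hat\varphi_j(t),0)$. The differential $d\hat\varphi_j(0)$ is a nonzero multiple of $\theta_{c_j}$. We may therefore choose the affine coordinates so that
$$d\hat\varphi_j(0)=dt_j.\tag{3}$$

**The domain $U$.** Let $\mu_t$ be the equilibrium measure of $f_t$, so $\mu_0=\mu_p^{\otimes N}$. Fix $b$. Choose a point of type $(1,b)$ in $Y^N$, with continuation $\omega(t)$.

Remove from $\mathbb C$ parallel rays issuing from the points of $P$, and let $\Omega$ be the $N$-th power of what remains. For a generic direction, $\Omega$ is simply connected, has full $\mu_0$-measure, and contains $\omega(0),c_1,\dots,c_k$. All $D^q$ inverse branches of $f_0^q$ exist on $\Omega$. They shrink compact sets uniformly as $q\to\infty$. For $p_L$ this is explicit. For a polynomial it holds because limits of inverse branches take values in the Julia set, and so are constant.

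Choose a connected finite union of balls $U\Subset\Omega$ containing these $k+1$ points, and an open set $U'\Subset U$ with $\mu_0(U')>0.9$. Any two points of $U$ are joined in $U$ by a path of bounded length. Fix $o\in U$. Fix $r>0$ such that the $Y_j$ and $\kappa_j^{-1}$ are defined for $|t|,|u|,|s|\le2r$, and the $Y_j$ have disjoint images in $U$.

## 4. Inverse branches that survive perturbation

We use the following standard facts [DiS]. The measure $\mu_t$ is ergodic, depends continuously on $t$, and satisfies $f_t^*\mu_t=D\mu_t$. Its Lyapunov exponents are at least $\frac12\log d$ [BD]. The function $t\mapsto\int\log|\mathrm{Jac}f_t|\,d\mu_t$ is finite and continuous [BB]. Put $\chi=\frac18\log d$.

**Proposition 4.1.** *For each $\delta>0$ there are a neighborhood $\Lambda$ of $0$ and an integer $m_0$ with the following property. For every $t^*\in\Lambda$ and $m\ge m_0$, there are at least $D^m/2$ holomorphic maps*
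$$g:\mathbb D(t^*,e^{-\delta m})\times U\to U\quad\text{with}\quad f_t^m(g(t,y))=y,\qquad\|\partial_yg\|\le e^{-\chi m}.$$

We call these maps *blocks* of length $m$ at $t^*$. Two such blocks that agree at one point coincide.

*Proof.* We use the Fubini–Study metric, which is comparable to the Euclidean metric on $U$. Put $\vartheta=\min(\chi/2,\delta/3)$. For an integer $\nu$ set
$$e_t(z)=\log^+\big(4e^{2\chi\nu}\|Df_t^\nu(z)^{-1}\|\big).$$
By the subadditive ergodic theorem, $\int e_0\,d\mu_0=o(\nu)$. Fix $\nu$ with $\int e_0\,d\mu_0<\vartheta\nu/10$.

This inequality persists for small $t$. Indeed $e_t\le w_t:=C_\nu-\log|\mathrm{Jac}f_t^\nu|$, so for each $T$,
$$e_t\le\min(e_t,T)+w_t-\min(w_t,T).$$
The integral of the right side is continuous in $t$. At $t=0$ it tends to $\int e_0\,d\mu_0$ as $T\to\infty$. Also $\mu_t(U')>0.9$ for small $t$.

The second derivatives of $(t,z)\mapsto f_t^\nu(z)$ are bounded. So the quantitative inverse function theorem gives constants $c_*,C_*$, with $C_*\ge1$, as follows. If $e=e_{t^*}(z)<\infty$, then the inverse branch of $f_t^\nu$ through $z$ exists for $(t,y)$ within $c_*\exp(-2e)$ of $(t^*,f_{t^*}^\nu(z))$. There its $y$-derivative is at most $\frac12\exp(e-2\chi\nu)$, and its $t$-derivative is at most $C_*\exp(e)$.

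Fix $r_0<\frac12c_*e^{-2\chi\nu}$. Choose $q_0$ and a parameter neighborhood $\Lambda'$ so that, for $q_0\le q<q_0+\nu$, all inverse branches of $f_t^q$ exist on $\Lambda'\times U$, with bounded derivatives and with images of diameter less than $r_0$. Take $\Lambda\Subset\Lambda'$ small, and write $m=q+\nu\ell$ with $q$ in this range.

For a point $z$ put $x_i=f_{t^*}^{\nu(\ell-i)}(z)$ and $\Sigma_i=\sum_{j=1}^ie_{t^*}(x_j)$. Let $E$ be the set of $z\in U'$ such that $f_{t^*}^m(z)\in U'$ and $\Sigma_i\le\vartheta\nu i$ for all $i\le\ell$. By invariance and the maximal ergodic inequality on the natural extension, $\mu_{t^*}(E)\ge0.7$.

Fix $z\in E$ and put $\rho=e^{-\delta m}$. Start with the branch of $f_t^{-q}$ through $x_0$. Compose successively with the branches of $f_t^{-\nu}$ through $x_1,x_2,\dots$. By induction, the $i$-th composition is defined on $\mathbb D(t^*,\rho)\times U$ and takes values within
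$$R_i=e^{\Sigma_i}\big(e^{-2\chi\nu i}r_0+2C_*\rho\big)$$
of $x_i$. The derivative bounds give the inductive step. The next branch is available because, for large $m$,
$$\exp\big(2e_{t^*}(x_i)\big)R_{i-1}\le e^{2\chi\nu}r_0+2C_*e^{-\delta m/3}<c_*.$$

The last composition $g$ has $\|\partial_yg\|\le Ce^{-3\chi\nu\ell/2}\le e^{-\chi m}$. It takes values in $U$, since $x_\ell=z\in U'$ and $R_\ell\to0$ uniformly as $m\to\infty$. So the sets $g(t^*,U)$, with $g$ a block, cover $E$. Each has measure at most $D^{-m}$, which gives the count. ∎

## 5. Many long critical orbits

An *$\varepsilon$-chain* with center $t^*$ and lengths $m_1,\dots,m_k$ is a tuple of holomorphic maps
$$\Gamma_j:\mathbb D(t^*,\sqrt\varepsilon)\times U\to\mathbb P^N,\qquad f_t^{m_j}(\Gamma_j(t,x))=x.$$
We require that $\mathbb D(t^*,\sqrt\varepsilon)\subset\Lambda$, and that $\Phi_j=(\varphi_j,\psi_j):=\kappa_j(t,\Gamma_j)$ is defined and satisfies
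$$|\Phi_j|\le r,\qquad\|\partial_x\Phi_j\|\le\varepsilon,\qquad\|\partial_t\Phi_j-(dt_j,0)\|\le\tfrac14-\sqrt\varepsilon,\qquad\varphi_j(t^*,o)=0.\tag{4}$$
It follows that $|\varphi_j(t^*,x)|\le C\varepsilon$ for all $x\in U$. Two chains are *disjoint* if there is no $(t,x_1,\dots,x_k)$ with $\Gamma_j(t,x_j)=\Gamma'_j(t,x_j)$ for all $j$.

**Proposition 5.1.** *Let $\eta>0$. There is $\delta\in(0,\chi/16k]$ such that the following holds for large $n$, with $\Lambda$ from Proposition 4.1 and $\varepsilon=e^{-\chi n/4k}$. For any lengths $m_j\in[n/2k,n]$, there are at least $n^{-\eta}D^{\sum m_j}$ pairwise disjoint $\varepsilon$-chains.*

*Proof.* Choose $A\ge3$ with $k\log2/\log A<\eta$, and put $\delta=\chi/(16kA)$.

*Starting.* The cycle on which $f_0(c_j)$ lands lies in the support of $\mu_0$. By equidistribution of preimages, some inverse branch of an iterate of $f_0$ maps $\overline U$ into a small neighborhood of the landing point. This branch persists for small $t$. Compose it with many turns of the contracting inverse branch along the cycle, and then pull back along the orbit of $\hat v_j(t)$.

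As the number of turns grows, the resulting maps converge to $\hat v_j(t)$, uniformly on a fixed neighborhood of $\{0\}\times\overline U$. Their derivatives converge too. By (3), for any fixed large $E_*$, a sufficiently large number of turns gives a tuple that restricts to an $e^{-E}$-chain for every $E\in[E_*,AE_*]$. Its lengths do not depend on $n$.

*Extending.* Let $\Gamma$ be an $\varepsilon$-chain, where for this step $\varepsilon$ is any sufficiently small number. Let $\varepsilon'\le\varepsilon/16$. Choose blocks $g_j$ at $t^*$ whose lengths $l_j\ge m_0$ satisfy
$$e^{-\chi l_j}\le\varepsilon',\qquad e^{-\delta l_j}\ge\varepsilon^{1/4}.\tag{5}$$
Put $\Gamma'_j(t,x)=\Gamma_j(t,g_j(t,x))$. By Cauchy's estimate, $\|\partial_tg_j\|\le C\varepsilon^{-1/4}$ on $\mathbb D(t^*,\sqrt\varepsilon)\times U$. Hence $\|\partial_x\Phi'_j\|\le\varepsilon'$ and
$$\|\partial_t\Phi'_j-(dt_j,0)\|\le\tfrac14-\sqrt\varepsilon+C\varepsilon^{3/4}\le\tfrac14-\sqrt{\varepsilon'}.$$
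The map $t\mapsto t-(\varphi'_j(t,o))_j$ is a $\frac14$-contraction that moves $t^*$ by $O(\varepsilon)$. It has a fixed point within $O(\varepsilon)$ of $t^*$. With that point as center, $\Gamma'$ restricts to an $\varepsilon'$-chain.

This gives at least $2^{-k}D^{\sum l_j}$ pairwise disjoint extensions. Extensions of disjoint chains are again disjoint.

*Scheduling.* Put $E_i=A^{i-R}\chi n/4k$ for $0\le i\le R$, with $R$ chosen so that $E_0\in[E_*,AE_*]$. Then $R\le\log n/\log A$. We extend the initial $e^{-E_0}$-chain $R$ times, obtaining $e^{-E_i}$-chains at step $i$.

For $i<R$ use blocks of length $\lceil E_i/\chi\rceil$. The length used before the last step is at most $n/8k+O(\log n)$. At the last step use the lengths that remain, which lie in $[n/4k,n]$. Thus all lengths at step $i$ lie in $[E_i/\chi,\,4kE_i/\chi]$, and (5) holds by the choice of $\delta$. The number of chains obtained is at least $c\,2^{-kR}D^{\sum m_j}\ge n^{-\eta}D^{\sum m_j}$. ∎

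## 6. The degree of the derivative map

Let $Z\subset B\times\mathbb P^N$ be the set of $(t,z_0)$ with $z_0$ of type $(0,n)$ (the *periodic case*) or of type $(n+1,b)$ (the *tail case*). As in §2, every component dominates $B$. The total degree of $Z$ over $B$ is at most $CD^n$.

Write $z_i=f_t^i(z_0)$. Put $i_j=(j-1)\lfloor n/k\rfloor$ for $1\le j\le k$, and $i_{k+1}=n$. Discard any component of $Z$ on which some $z_{i_j}$ lies identically at infinity. Define rational functions on $Z$ by
$$\xi_{j,l}=\frac{\partial}{\partial t_j}\big(l\text{-th affine coordinate of }z_{i_j}\big),\qquad1\le j\le k,\quad 1\le l\le N.$$
The degree of a rational map $Z\dashrightarrow(\mathbb P^1)^k$ means the cardinality of a general fiber.

**Proposition 6.1.** *For each $\eta>0$ and all large $n$,*
$$\sum_{l_1,\dots,l_k}\deg(\xi_{1,l_1},\dots,\xi_{k,l_k})\ge c\,n^{k-\eta}D^n.$$

*Proof.* Put $\varepsilon=e^{-\chi n/4k}$. Let $L\ge2$ bound $\|Df_t\|$ for small $t$. Fix $\gamma\in(0,1/4k]$ such that $L^{\gamma n}\le\varepsilon^{-1/8}$. A *datum* consists of:

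- integers $\tau_1,\dots,\tau_k\in[\gamma n/2,\gamma n]$;
- one of the chains of Proposition 5.1, with lengths $m_j=i_{j+1}-i_j-\tau_j-1$;
- blocks $g_j$ of lengths $\tau_j$ at the center $t^*$ of that chain.

Since $\sum(m_j+\tau_j)=n-k$, there are at least $c\,n^{k-\eta}D^n$ data. We show that each contributes its own point to a general fiber.

*Step 1: closing the orbit.* Given a datum, define
$$y_j=Y_j(t,u_j,s_j),\qquad x_j=g_j(t,y_j).$$
Put $x_{k+1}=x_1$ in the periodic case and $x_{k+1}=\omega(t)$ in the tail case. Each $g_j$ is defined over $\mathbb D(t^*,\varepsilon^{1/4})$. So for $|t-t^*|\le\sqrt\varepsilon$, the $t$-derivatives of $x_j$ are $O(\varepsilon^{-1/4})$, and its $(u,s)$-derivatives are $O(1)$. Consider the equations
$$(u_j^2,s_j)=\Phi_j(t,x_{j+1}),\qquad1\le j\le k.\tag{6}$$
A solution is an orbit with $z_{i_j}=x_j$, $z_{i_j+\tau_j}=y_j$ and $z_n=x_{k+1}$.

Let $C_1$ be a large constant and let $|u|\le C_1\sqrt\varepsilon$. By (4), the map
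$$(t,s)\mapsto\big(t_j-\varphi_j(t,x_{j+1})+u_j^2,\ \psi_j(t,x_{j+1})\big)_j$$
is a $\frac12$-contraction of $\{|t-t^*|\le\sqrt\varepsilon/2,\ |s|\le r\}$ into itself. Its $u$-derivative is $O(\sqrt\varepsilon)$. So (6) has a holomorphic solution $(t(u),s(u))$, which varies by $O(\varepsilon)$ over this polydisc.

In the tail case $z_0$ has type $(n+1,b)$. In the periodic case, the orbit at $u=0$ meets the critical set exactly $k$ times in $n$ steps, at the distinct points $y_j$. Its exact period is therefore $n$, and the same holds for general $u$.

*Step 2: the derivatives.* Since $g_j$ inverts $f_t^{\tau_j}$, we have $|\partial x_j/\partial u_j|\ge cL^{-\tau_j}\ge c\varepsilon^{1/8}$. This partial derivative is taken with $t$ and $s$ fixed. Choose a coordinate $l_j$ in which it is largest at $u=0$. Let $\sigma_j(u)$ be that coordinate of the derivative, evaluated along the solution. Then $c\varepsilon^{1/8}\le|\sigma_j(0)|\le C$. By Cauchy's estimates,
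$$\sigma_j(u)=\sigma_j(0)+O(\sqrt\varepsilon)=\sigma_j(0)(1+o(1)).$$

Restrict to the smaller polydisc
$$u_j=\tfrac12\sigma_j(0)\sqrt\varepsilon\,\zeta_j,\qquad|\zeta_j-1|\le\tfrac12.$$
There $|u_j|\ge c\varepsilon^{5/8}$. Differentiating (6) gives
$$ds=O(|dt|+\varepsilon|du|),\qquad2u_j\,du_j=\partial_t\varphi_j\cdot dt+O\big(\varepsilon^{3/4}|dt|+\varepsilon|du|\big).$$
Hence $|du|\le C\varepsilon^{-5/8}|dt|$, so $t$ is a local coordinate on this polydisc. In that coordinate,
$$\frac{\partial s}{\partial t_j}=O(1),\qquad2u_j\frac{\partial u_j}{\partial t_j}=\beta_j+O(\varepsilon^{3/8}).$$
Here $\beta_j=(\partial\varphi_j/\partial t_j)(t,x_{j+1})$, and $|\beta_j-1|\le\frac14$ by (4). Since $\xi_{j,l_j}=\sigma_j\,\partial u_j/\partial t_j+O(\varepsilon^{-1/4})$, we obtain
$$\sqrt\varepsilon\,\zeta_j\,\xi_{j,l_j}=\beta_j+o(1),$$
uniformly in $\zeta$ and in the datum.

Let $\lambda\in\mathbb C^k$ satisfy $|\lambda_j-1|<\frac1{10}$ for all $j$. The map $\zeta\mapsto(\sqrt\varepsilon\,\zeta_j\xi_{j,l_j}/\lambda_j)_j$ sends the closed polydisc into its interior. By Brouwer's theorem it has a fixed point. At that point
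$$\xi_{j,l_j}=\lambda_j/\sqrt\varepsilon\quad\text{for all }j.\tag{7}$$

Proper analytic subsets of these finitely many polydiscs have images of measure zero. So for almost every $\lambda$, all the solutions of (7) lie in any prescribed dense Zariski open subset of $Z$. They are therefore counted by the degrees.

*Step 3: different data give different points.* At the point constructed, $\|Df_t(y_j)^{-1}\|\ge c/|u_j|\ge c\varepsilon^{-1/2}$. For $i_j\le i<i_j+\tau_j$, the map $Df_t(z_i)^{-1}$ is a product of $\partial_yg_j$ and $\tau_j-1$ forward derivatives. Its norm is thus at most $CL^{\tau_j}\le C\varepsilon^{-1/8}$.

So $\tau_j$ is the least $\tau\ge0$ with $\|Df_t(z_{i_j+\tau})^{-1}\|>\varepsilon^{-1/4}$, and the point determines it. The point then determines the chain, by disjointness. Finally it determines the blocks, because $g_j(t,y_j)=x_j$. ∎

## 7. The canonical class

Let $X$ be a smooth projective model of a component of $Z$, on which the projection $\pi:X\to\mathbb P^k$, the $z_i$ and the $\xi_{j,l}$ are morphisms. Define nef classes
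$$h=\pi^*\mathcal O(1),\qquad h_i=z_i^*\mathcal O(1),\qquad G_{j,l}=\xi_{j,l}^*\mathcal O(1).$$
Write $A\le A'$ if $A'-A$ is pseudoeffective.

**Lemma 7.1.** *With $C$ independent of $n$ and $X$:*

(a) $h_i\le Ch$;

(b) $G_{j,l}\le K_X+Ch$;

(c) $G_{j,l}\le Cnh$.

*Proof.* (a) Let $F_0,\dots,F_N$ be the forms of bidegree $(1,d)$ defining $f_t$. Then $h_{i+1}=h+dh_i-E_i$, where $E_i$ is the common divisor of the sections $F_m(t,z_i)$. By the Nullstellensatz, there is a nonzero form $\varrho(t)$ whose product with a power of each homogeneous coordinate lies in the ideal $(F_0,\dots,F_N)$. Hence $E_i\le\pi^*\operatorname{div}\varrho$, and $dh_i\le h_{i+1}+Ch$.

Iterating gives $h_i\le d^{-m}h_{i+m}+Ch$. The orbit is finite, so only finitely many classes $h_{i+m}$ occur. Let $m\to\infty$.

(b) Let $y$ be the $l$-th coordinate of $z_{i_j}$. Put $\omega_0=dt_1\wedge\dots\wedge dt_k$, and let $\omega_1$ be obtained by replacing $dt_j$ with $dy$. The differential of a function has poles bounded by twice its polar divisor. So $\omega_0$ and $\omega_1$ are sections of $K_X+2kh+2h_{i_j}$. Their ratio is $\xi_{j,l}$. Hence $G_{j,l}\le K_X+2kh+2h_{i_j}$, and (a) applies.

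(c) Choose an affine chart for each of the $n+O(1)$ orbit points, and differentiate the equations $z_{i+1}=f_t(z_i)$ with respect to $t_j$. After clearing denominators, this is a square linear system for the $\partial z_i/\partial t_j$. The coefficients in its $i$-th group of $N$ rows are polynomials of bounded degree in $(t,z_i)$.

Up to a nonzero factor, its determinant is $\det(I-\text{multiplier matrix of the cycle})$. This is not identically zero, since $X$ dominates $M$ and the cycles of a general map are simple. By Cramer's rule, $\xi_{j,l}$ is a ratio of two sections of $Cnh+C\sum_ih_i$. Now use (a). ∎

**Proof of Theorem 2.** Put $G=\sum_{j,l}G_{j,l}$. The degree of $(\xi_{1,l_1},\dots,\xi_{k,l_k})$ on $X$ is $G_{1,l_1}\cdots G_{k,l_k}$, and all mixed products of nef classes are nonnegative. Apply Proposition 6.1 with $\eta/2$ in place of $\eta$, and sum over the components of $Z$:
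$$\sum_XG^k\ge c\,n^{k-\eta/2}D^n,\qquad\sum_Xh^k\le CD^n.$$
So some component has $G^k\ge c\,n^{k-\eta/2}h^k$. By Lemma 7.1(c), $G^{k-1}h\le Cn^{k-1}h^k$.

Siu's criterion [La, Theorem 2.2.15] says that a difference $A-A'$ of nef classes is big if $A^k>kA^{k-1}A'$. Hence $G-cn^{1-\eta/2}h$ is big. By Lemma 7.1(b), $G\le kN(K_X+Ch)$. Therefore, for large $n$,
$$K_X-Th\ \text{ is big, where }T=c\,n^{1-\eta/2}.\tag{8}$$

It remains to descend to $W$, which is irreducible by Theorem 1(1). Blowing up preserves (8), so we may assume that the natural dominant map $\rho:X\to W$ is a morphism.

Let $B^\circ\subset B$ be a dense open set on which $B\to M$ is étale and $f_t$ has no nontrivial automorphism. Let $\Delta\subset\mathbb P^k$ be a hypersurface containing the complement of $B^\circ$. Let $e$ be the degree of $B\to M$. None of these depends on $n$.

The variety $W\times_{\overline M}B^\circ$ is étale over $W$, hence smooth. Since $f_t$ has no automorphisms, $\pi^{-1}(B^\circ)$ maps birationally to one of its components. Thus $\deg\rho\le e$, and every ramification divisor of $\rho$ that is not contracted lies over $\Delta$. The ramification divisor $R=K_X-\rho^*K_W$ therefore satisfies
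$$\rho_*R\le e\,\rho_*\pi^*\Delta\le C\rho_*h.$$
Also $\rho^*q^*H\le Ch$, because $\mathbb P^k\dashrightarrow\overline M$ is given by forms of fixed degree.

Pushforward by $\rho$ preserves bigness and pseudoeffectivity. So the left side of
$$\rho_*(K_X-Th)\le(\deg\rho)K_W-(T-C)\rho_*h\le(\deg\rho)\Big(K_W-\frac{T-C}{C}\,q^*H\Big)$$
is big, and hence so is the right side. For large $n$ we have $(T-C)/C\ge n^{1-\eta}$. ∎

**Proof of Theorem 1(2).** By Theorem 2 there is $b_0$ such that $M(0,b)$ is of general type for all $b\ge b_0$. For each $b<b_0$ there is also $a(b)$ such that $M(a(b),b)$ is of general type.

Suppose $M[\mathcal P]$ is nonempty. An endomorphism has at most $2D^{a+b}$ points of type $(a,b)$. So if
$$|\mathcal P|>\sum_{b<b_0}\ \sum_{a<a(b)}2D^{a+b},$$
then $\mathcal P$ contains a point of type $(0,b)$ with $b\ge b_0$, or of type $(a(b),b)$ with $b<b_0$. Forgetting everything except that orbit gives a dominant, generically finite map from $M[\mathcal P]$ to a variety of general type. Hence $M[\mathcal P]$ is of general type. ∎

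## References

[BB] G. Bassanelli, F. Berteloot, *Bifurcation currents in holomorphic dynamics on $\mathbb P^k$*, J. Reine Angew. Math. 608 (2007).

[B+] R. Benedetto, P. Ingram, R. Jones, M. Manes, J. Silverman, T. Tucker, *Current trends and open problems in arithmetic dynamics*, Bull. Amer. Math. Soc. 56 (2019).

[BCE] J. Blanc, J. K. Canci, N. Elkies, *Moduli spaces of quadratic rational maps with a marked periodic point of small order*, Int. Math. Res. Not. (2015).

[BD] J.-Y. Briend, J. Duval, *Exposants de Liapounoff et distribution des points périodiques d'un endomorphisme de $\mathbb{CP}^k$*, Acta Math. 182 (1999).

[BE] X. Buff, A. Epstein, *Bifurcation measure and postcritically finite rational maps*, in Complex Dynamics: Families and Friends, A K Peters, 2009.

[Di] L. Diaz, *Moduli spaces of degree two rational maps with portraits up to six points*, arXiv:2606.20982.

[DiS] T.-C. Dinh, N. Sibony, *Dynamics in several complex variables: endomorphisms of projective spaces and polynomial-like mappings*, Lecture Notes in Math. 1998, Springer, 2010.

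[DH] A. Douady, J. Hubbard, *A proof of Thurston's topological characterization of rational functions*, Acta Math. 171 (1993).

[DP] J. Doyle, B. Poonen, *Gonality of dynatomic curves and strong uniform boundedness of preperiodic points*, Compos. Math. 156 (2020).

[DS] J. Doyle, J. Silverman, *Moduli spaces for dynamical systems with portraits*, Illinois J. Math. 64 (2020).

[Fa] N. Fakhruddin, *The algebraic dynamics of generic endomorphisms of $\mathbb P^n$*, Algebra Number Theory 8 (2014); arXiv:1211.7198.

[GT] I. Gorbovickis, J. Taflin, *Independence of multipliers in several variables complex dynamics*, arXiv:2411.12856.

[JX] Z. Ji, J. Xie, *Genus and gonality of small curves, dynamical uniform boundedness, and bifurcation*, arXiv:2607.12561.

[La] R. Lazarsfeld, *Positivity in Algebraic Geometry I*, Springer, 2004.

[Mi] J. Milnor, *Remarks on quadratic rational maps*, arXiv:math/9209221.
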